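\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SN}{\mathbb{S}_N}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Uniform smoothing for the Landau equation]{Smoothing and relaxation for the Landau equation, uniformly in the datum and in the number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kac's conservative $N$-particle system for the Landau equation, with hard potentials or Maxwellian molecules, satisfies a logarithmic Sobolev inequality whose constant does not depend on $N$. The inequality holds in the strong dimensional form known for round spheres. It gives exponential decay of the entropy at a rate independent of $N$, for every initial density, and bounds the heat kernel by $(1-e^{-t/K})^{-KN}$. This solves the entropic form of Kac's problem for these collisions. For soft potentials the inequality is false. For the Landau equation itself we prove that the relative entropy $H$ and the entropy production $D$ satisfy $H\le K\log(1+D)$, with one constant for all normalized densities. As a result, for hard potentials, analytic smoothing and exponential relaxation hold with constants that depend on the solution only through its mass and temperature.
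\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spatially homogeneous Landau equation
\begin{equation}\label{Landau}
\partial_t f=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big[f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big]\,dv_*,
\end{equation}
where
\[
a(z)=|z|^\gamma\big(|z|^2\,\mathrm{Id}-z\otimes z\big),
\]
and the particle system from which it is derived. Unless stated otherwise $\gamma\ge0$. This includes Maxwellian molecules ($\gamma=0$) and hard potentials ($0<\gamma\le1$). After a translation and a rescaling, the conserved quantities take the values
\begin{equation}\label{normal}
\int f\,dv=1,\qquad \int vf\,dv=0,\qquad \int|v|^2f\,dv=3,
\end{equation}
and the equilibrium is $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. We write $z=v-v_*$, $f_*=f(v_*)$, and $\xi=\nabla f/f$ on the set where $f>0$. The relative entropy, the relative Fisher information and the entropy production are
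\begin{gather*}
H(f|M)=\int f\log\frac fM\,dv,\qquad I(f|M)=\int f\,|\xi+v|^2\,dv,\\
D(f)=\frac12\iint ff_*\,|z|^\gamma\,|z\times(\xi-\xi_*)|^2\,dv\,dv_*.
\end{gather*}

The regularity theory of \eqref{Landau} is guided by the analogy with the heat and Fokker--Planck equations. For hard potentials, Desvillettes and Villani \cite{DV1} constructed solutions that are smooth for $t>0$. Chen, Li and Xu \cite{CLX} proved that these solutions are analytic, and Fournier and Heydecker \cite{FH} extended both results to measure data. For Maxwellian molecules see Morimoto and Xu \cite{MX}. The estimates in \cite{DV1,CLX} depend on the initial entropy. They use the ellipticity of $a*f$, which is lost when $f$ concentrates near a line. The lower bounds for $D(f)$ in \cite{DV2,Des,ABDL} likewise involve information on $f$ beyond \eqref{normal}, and the constant in the exponential convergence theorem of \cite{Car1} depends on the datum.

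For the Fokker--Planck equation there is no such dependence. Entropy creation and relaxation both follow from one inequality, that of Stam \cite{Stam}, which holds for every density and has the same form in every dimension. We shall show that the Landau dynamics has both of these features. The role of the dimension is played by the number of particles.

We now introduce the particle system. Let
\[
\SN=\Big\{V=(v_1,\dots,v_N)\in\R^{3N}:\ \sum_i v_i=0,\ \sum_i|v_i|^2=3N\Big\}.
\]
This is a round sphere of dimension $3N-4$ and radius $\sqrt{3N}$. Its uniform probability measure is denoted by $\sigma$. Put $v_{ij}=v_i-v_j$, and let $e_1,e_2,e_3$ be the canonical basis of $\R^3$. The vector field
\[
X_{ij}^k=(e_k\times v_{ij})\cdot(\nabla_{v_i}-\nabla_{v_j})
\]
rotates $v_{ij}$ and leaves $v_i+v_j$ and the other velocities fixed. It therefore preserves $\SN$, $\sigma$ and $|v_{ij}|$. The generator of the system and its Dirichlet form are
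\begin{gather*}
L_N=\frac1N\sum_{i<j}|v_{ij}|^\gamma\sum_{k=1}^3(X_{ij}^k)^2,\\
\E_N(g)=\frac1N\sum_{i<j}\int|v_{ij}|^\gamma\,\big|v_{ij}\times(\nabla_{v_i}g-\nabla_{v_j}g)\big|^2d\sigma .
\end{gather*}
We denote by $e^{tL_N}$ the symmetric Markov semigroup of the closure of $\E_N$ from $C^\infty(\SN)$. For $F\ge0$ we set
\[
\Ent(F)=\int F\log F\,d\sigma-\Big(\int F\,d\sigma\Big)\log\int F\,d\sigma.
\]
This is the Landau version of Kac's model \cite{Kac}. It was studied in \cite{KL,MPS}, and its convergence to \eqref{Landau} for $\gamma\in[0,1]$ in \cite{Car2,FG}. Recent relative entropy estimates are in \cite{FLW} and, for the Coulomb potential, in \cite{FW}.

Let us recall what is known about the relaxation of such systems. Kac proposed to understand the trend to equilibrium through estimates for the particle system that are uniform in $N$. For his jump process a uniform spectral gap was obtained in \cite{Jan,CCL1}, and for hard spheres in three dimensions in \cite{CCL2}. A spectral gap is not enough for Kac's purpose, because the $L^2$ norm of a product density grows exponentially with $N$. What is needed is a uniform inequality between the entropy and its production, that is, the particle form of Cercignani's conjecture. For Kac's jump process with constant collision rate this inequality is false, as Einav \cite{Ein1,Ein2} showed. It also fails for the Boltzmann equation with the usual cutoff kernels \cite{BC}. Villani \cite{Vil} proved it for the one-dimensional model with a quadratic collision rate; see also \cite{CCE}. Relaxation estimates uniform in $N$ for chaotic initial laws were obtained by Mischler and Mouhot \cite{MM} for Boltzmann collisions, and by Carrapatoso \cite{Car2} for Landau collisions with $\gamma=0$. To our knowledge, a uniform entropy inequality for $L_N$ was not known for any value of $\gamma$.

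Our main result is the following.

\begin{thm}\label{main}
{\rm(i)} Let $\gamma\ge0$. There are constants $K$ and $N_0$, depending only on $\gamma$, such that for all $N\ge N_0$ and all $g\in C^\infty(\SN)$ with $\int g^2d\sigma=1$,
\begin{equation}\label{LSI}
\Ent(g^2)\le KN\log\Big(1+\frac{\E_N(g)}{N}\Big)\le K\,\E_N(g).
\end{equation}

{\rm(ii)} If $-3\le\gamma<0$, the best constant in the inequality $\Ent(g^2)\le K\E_N(g)$ tends to infinity with $N$.
\end{thm}

The linear bound in \eqref{LSI} governs relaxation, and the logarithmic bound governs smoothing.

\begin{thm}\label{semigroup}
Let $\gamma\ge0$ and $N\ge N_0$. For every probability density $F$ on $\SN$ and every $t>0$,
\begin{equation}\label{decay}
\Ent(e^{tL_N}F)\le e^{-4t/K}\Ent(F).
\end{equation}
The operator $e^{tL_N}$ has a bounded kernel $p_t$ with respect to $\sigma$, and
\begin{equation}\label{kernel}
(N-1)e^{-Ct}\le\|p_t-1\|_{L^\infty}\le\big(1-e^{-t/K}\big)^{-KN}-1,
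\end{equation}
where $C$ depends only on $\gamma$.
\end{thm}

Thus the entropy per particle at time $t$ is at most $-K\log(1-e^{-t/K})$, whatever the initial density. The time needed for $p_t$ to become uniformly close to $1$ is of exact order $\log N$.

The same method applies to the Landau equation. It gives a strengthened form of Cercignani's conjecture with no a priori bound on the density. We may take the same constant $K$ in all our statements.

\begin{thm}\label{meanfield}
Let $\gamma\ge0$ and $q=13+3\gamma/2$. Every $f\ge0$ with $\sqrt f\in H^1(\R^3)$ that satisfies \eqref{normal} obeys
\begin{equation}\label{stam}
I(f|M)\le K\,D(f)\big(1+D(f)\big)^q,\qquad H(f|M)\le K\log\big(1+D(f)\big).
\end{equation}
\end{thm}

We call $f$ a \emph{regular solution} if $f\in C^1(]0,\infty[\,;\mathcal S(\R^3))$, $f\ge0$, and \eqref{Landau} and \eqref{normal} hold for $t>0$. Nothing is assumed at $t=0$. For $0<\gamma\le1$ this class contains, after normalization, the solutions of \cite{DV1}. By \cite{FH} it also contains the weak solutions issued from any measure of finite energy other than a Dirac mass.

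\begin{thm}\label{universal}
Let $\gamma\ge0$. Every regular solution satisfies
\begin{equation}\label{univH}
H(f(t)|M)\le-K\log\big(1-e^{-t/K}\big),\qquad t>0.
\end{equation}
If $0<\gamma\le1$, then for each $t_0>0$ there are $c_0,C>0$, depending only on $\gamma$ and $t_0$, such that every regular solution satisfies
\begin{equation}\label{univA}
\big\|e^{c_0(-\triangle_v)^{1/2}}\big(f(t)-M\big)\big\|_{L^2(\R^3)}\le Ce^{-t/(4K)},\qquad t\ge t_0.
\end{equation}
\end{thm}

\begin{rmk}
In \cite{CLX} the analytic norm is bounded by $C(t+1)$, with $c_0$ and $C$ depending on the initial entropy. Estimate \eqref{univA} uses that theorem and removes all dependence on the datum.
\end{rmk}

\begin{rmk}
Suppose that $f$ has mass $\rho$ and temperature $T$, and let $M_f$ be the Maxwellian with the same conserved quantities. By scaling, \eqref{stam} gives
\[
D(f)\ge\rho^2\,T^{\gamma/2}\big(e^{H(f|M_f)/(K\rho)}-1\big).
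\]
This can be applied at each point of space in the inhomogeneous equation, without any hydrodynamic bounds.
\end{rmk}

\begin{rmk}
The constants $K$ and $N_0$ are computable, but far from optimal. We do not treat the finitely many values $N<N_0$, and we make no claim about the Boltzmann equation.
\end{rmk}

The difficulty in Theorem \ref{main} is that $L_N$ is not elliptic. If all the $v_i$ and all the $\nabla_{v_i}g$ are parallel to one direction, the integrand of $\E_N$ vanishes. We measure the distance to such configurations by a function $\theta$ and prove two estimates. First, the ellipticity constant is at least a fixed power of $\theta$. Second, $\E_N$ controls $N\theta^{-1/2}$ where $\theta$ is small, through a Hardy inequality. In the Sobolev inequality on $\SN$ the powers of $\theta$ appear only under a logarithm, so the second estimate pays for the loss in the first.

The first estimate is in the spirit of \cite{DV2,Des}, where $\xi$ is recovered from $z\times(\xi-\xi_*)$. Alignment of the velocities also appears as an obstruction in Rousset's coupling estimates \cite{Rou}. The use of Lyapunov functions to prove functional inequalities is classical; see \cite{CGWW}. The main new ingredient is the Hardy inequality, with its factor $N$.

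Section \ref{section2} contains the proofs of the four theorems. They rely on the ellipticity estimate, Lemma \ref{crucial}, which is proved in Section \ref{section3}.

\section{Proof of the main results}\label{section2}

The letter $C$ denotes constants that depend only on $\gamma$. Let $\mathcal P$ be the set of probability measures $\mu$ on $\R^3$ with $\int v\,d\mu=0$ and $\int|v|^2d\mu=3$. We write $\jv=(1+|v|^2)^{1/2}$. It is convenient to truncate the potential, and we put
\[
\alpha(z)=\min(|z|,1)^\gamma,\qquad \tilde a(z)=\alpha(z)\big(|z|^2\,\mathrm{Id}-z\otimes z\big)\le a(z).
\]
For $\mu\in\mathcal P$ we have $\int|z|^2d\mu(v_*)=|v|^2+3$. Since $\alpha(z)|z|^2\ge|z|^2-1$, it follows that
\begin{equation}\label{trace}
\jv^2\le\int\alpha(z)|z|^2\,d\mu(v_*)\le\int|z|^2\,d\mu(v_*)\le3\jv^2 .
\end{equation}
The weak form of the truncated Landau operator is
\[
\mathcal A_\mu(\psi)=\iint\big[\tilde a(z):\nabla^2\psi(v)-4\alpha(z)\,z\cdot\nabla\psi(v)\big]\,d\mu(v)\,d\mu(v_*).
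\]

Next we define the function $\theta$. Let $\omega(v)=(1,v)/\jv$, a unit vector of $\R^4$. Let $\mathcal G$ be the set of orthogonal projections of $\R^4$ of rank two. It is a compact homogeneous manifold of dimension four, and $dP$ denotes its invariant probability measure. For $P\in\mathcal G$ and $\mu\in\mathcal P$, set
\[
\psi_P(v)=|P\omega(v)|^2,\qquad \theta_P(\mu)=\int\psi_P\,d\mu,\qquad \theta(\mu)=\min_{P\in\mathcal G}\theta_P(\mu).
\]
Then $\theta(\mu)=0$ exactly when $\mu$ is carried by a line. Also $\theta(\mu)\le1/2$, because $\psi_P+\psi_{\mathrm{Id}-P}=1$.

Our first lemma says that collisions push a measure away from every line at a definite speed.

\begin{lem}\label{drift}
Let $C_0=114$. For all $\mu\in\mathcal P$ and $P\in\mathcal G$,
\begin{gather}
\mathcal A_\mu(\psi_P)\ge2-C_0\sqrt{\theta_P(\mu)},\label{drift1}\\
\iint|z|^2|\nabla\psi_P(v)|^2\,d\mu(v)\,d\mu(v_*)\le12\,\theta_P(\mu).\label{drift2}
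\end{gather}
\end{lem}

\begin{proof}
For a unit vector $h\in\R^3$ we have
\[
\partial_h\omega=\frac{(0,h)}{\jv}-\frac{v\cdot h}{\jv^2}\,\omega,\qquad |\partial_h\omega|\le\frac1{\jv},\qquad|\partial_h^2\omega|\le\frac6{\jv^2}.
\]
Hence $|\nabla\psi_P|\le2|P\omega|/\jv$, and \eqref{drift2} follows from \eqref{trace}. Moreover
\[
\partial_h^2\psi_P=2|P\partial_h\omega|^2+2P\omega\cdot\partial_h^2\omega\ge\frac{2|P(0,h)|^2-16|P\omega|}{\jv^2}.
\]

Let $z\ne0$, let $h_1,h_2$ be an orthonormal basis of $z^\perp$, and let $e_0=(1,0,0,0)$. The vectors $e_0$, $(0,z/|z|)$, $(0,h_1)$, $(0,h_2)$ form an orthonormal basis of $\R^4$. As $P$ has trace two,
\[
|P(0,h_1)|^2+|P(0,h_2)|^2\ge1-|Pe_0|^2\ge0.
\]
Therefore
\[
\tilde a(z):\nabla^2\psi_P(v)\ge\frac{\alpha(z)|z|^2}{\jv^2}\Big(2\big(1-|Pe_0|^2\big)-32|P\omega(v)|\Big).
\]
We integrate this with \eqref{trace}. In the first order term of $\mathcal A_\mu$ we use $\int|z|\,d\mu(v_*)\le\sqrt3\jv$. The result is
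\[
\mathcal A_\mu(\psi_P)\ge2\big(1-|Pe_0|^2\big)-(96+8\sqrt3)\int|P\omega|\,d\mu .
\]
Here $\int|P\omega|\,d\mu\le\sqrt{\theta_P}$. Finally, $\mu$ has mean zero, so $e_0=\int\jv\,\omega\,d\mu$. Since $\int\jv^2d\mu=4$, we get $|Pe_0|^2\le|Pe_0|\le2\sqrt{\theta_P}$. This proves \eqref{drift1}.
\end{proof}

The second lemma is the ellipticity estimate. As before, $q=13+3\gamma/2$.

\begin{lem}\label{crucial}
Let $\pi$ be a probability measure on the pairs $(v,\xi)\in\R^3\times\R^3$ whose first marginal $\mu$ belongs to $\mathcal P$, and assume $\theta(\mu)>0$. Then
\[
\inf_{b\in\R^3,\ \lambda\in\R}\int|\xi-b-\lambda v|^2\,d\pi\le\frac{C}{\theta(\mu)^q}\iint\alpha(z)\,|z\times(\xi-\xi_*)|^2\,d\pi\,d\pi_* .
\]
\end{lem}

Its proof is postponed to Section \ref{section3}.

We transfer these lemmas to the particle system. For $V\in\SN$ the empirical measure $\mu_V=N^{-1}\sum_i\delta_{v_i}$ belongs to $\mathcal P$. We regard $\theta_P$ and $\theta$ as functions of $V$ through $\mu_V$. For $N\ge3$ we have $\theta>0$ almost everywhere. Define
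\[
\tilde L=\frac1N\sum_{i<j}\alpha(v_{ij})\sum_k(X^k_{ij})^2,\qquad
\tilde\Gamma(g,w)=\frac1N\sum_{i<j}\alpha(v_{ij})\sum_kX^k_{ij}g\;X^k_{ij}w,
\]
and $\tilde\Gamma(g)=\tilde\Gamma(g,g)$. Since $\alpha(v_{ij})$ is constant along the flow of $X_{ij}^k$,
\[
-\int g\,\tilde Lw\,d\sigma=\int\tilde\Gamma(g,w)\,d\sigma.
\]
Also $\int\tilde\Gamma(g)\,d\sigma\le\E_N(g)$. A direct computation gives
\[
\sum_k(X_{ij}^k)^2\psi(v_i)=\big(|v_{ij}|^2\,\mathrm{Id}-v_{ij}\otimes v_{ij}\big):\nabla^2\psi(v_i)-4v_{ij}\cdot\nabla\psi(v_i),
\]
so that $\tilde L\theta_P=\mathcal A_{\mu_V}(\psi_P)$. Furthermore
\[
\tilde\Gamma(\theta_P)=\frac1{2N}\iint\alpha(z)\big|z\times\big(\nabla\psi_P(v)-\nabla\psi_P(v_*)\big)\big|^2d\mu_V(v)\,d\mu_V(v_*).
\]
Lemma \ref{drift} thus yields
\begin{equation}\label{driftN}
\tilde L\theta_P\ge2-C_0\sqrt{\theta_P},\qquad\tilde\Gamma(\theta_P)\le\frac{24}N\,\theta_P .
\end{equation}

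Let $\nabla_S$ be the gradient on $\SN$. Extend $g$ smoothly to $\R^{3N}$ and put $\xi_i=\nabla_{v_i}g$. The normal space to $\SN$ at $V$ consists of the vectors $(b+\lambda v_i)_{1\le i\le N}$. Hence
\[
|\nabla_Sg|^2=\min_{b,\lambda}\sum_i|\xi_i-b-\lambda v_i|^2.
\]
Lemma \ref{crucial}, applied to $\pi=N^{-1}\sum_i\delta_{(v_i,\xi_i)}$, now gives the pointwise bound
\begin{equation}\label{ellN}
\theta^q\,|\nabla_Sg|^2\le C\,\tilde\Gamma(g).
\end{equation}

The region where $\theta$ is small is controlled by the following Hardy inequality.

\begin{prop}\label{hardy}
There is a constant $\theta_*\in\,]0,1[$ such that for all $N\ge400$ and all $g\in C^\infty(\SN)$,
\[
\int_{\{\theta\le\theta_*\}}\frac{g^2}{\sqrt\theta}\,d\sigma\le\frac CN\,\E_N(g)+C\,2^{-N/100}\int g^2\,d\sigma .
\]
\end{prop}

\begin{proof}
For any smooth positive function $W$ on $\SN$,
\begin{equation}\label{ground}
\int\frac{-\tilde LW}{W}\,g^2\,d\sigma=\int\Big(2\frac gW\,\tilde\Gamma(g,W)-\frac{g^2}{W^2}\,\tilde\Gamma(W)\Big)d\sigma\le\E_N(g).
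\end{equation}
We construct a suitable $W$ by averaging over $\mathcal G$. Let $s=N/100\ge4$ and $\theta_0=C_0^{-2}$. For a small $\eta>0$, put
\[
u_P=\theta_P+\eta,\qquad W_P=\Big(\frac{\theta_0}{2u_P}\Big)^s,\qquad Z=\int_{\mathcal G}W_P\,dP,\qquad W=1+Z.
\]
By the chain rule, \eqref{driftN} and the inequality $24(s+1)/N\le1/2$,
\[
-\tilde LW_P=\frac{sW_P}{u_P}\Big(\tilde L\theta_P-(s+1)\frac{\tilde\Gamma(\theta_P)}{u_P}\Big)\ge\frac{sW_P}{u_P}\Big(\tilde L\theta_P-\frac12\Big).
\]
Where $\theta_P\le\theta_0$ we have $\tilde L\theta_P\ge1$. Where $\theta_P>\theta_0$ we have $\tilde L\theta_P\ge-C_0$ and $W_P/u_P\le2^{-s}/\theta_0$. Since $1/(2u_P)=W_P^{1/s}/\theta_0$, in both cases
\[
-\tilde LW_P\ge\frac s{\theta_0}\Big(W_P^{1+1/s}-(C_0+1)2^{-s}\Big).
\]
We integrate in $P$, apply Jensen's inequality and divide by $W\ge1$. This gives
\begin{equation}\label{lyap}
\frac{-\tilde LW}{W}\ge\frac s{\theta_0}\Big(\frac{Z}{1+Z}\,Z^{1/s}-(C_0+1)2^{-s}\Big).
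\end{equation}

It remains to bound $Z$ from below. Fix $V$, let $P_*$ be a minimizer of $\theta_P$, and let $\theta'=\theta+\eta\le1$. Minkowski's inequality gives
\[
\sqrt{\theta_P}\le\sqrt{\theta}+\|P-P_*\|,
\]
where $\|\cdot\|$ is the operator norm. So $u_P\le5\theta'$ on the ball $\|P-P_*\|\le\sqrt{\theta'}$. Since $\mathcal G$ has dimension four, this ball has measure at least $c_1\theta'^2$, with an absolute constant $c_1\in\,]0,1]$. Using $s\ge4$ we obtain
\[
Z^{1/s}\ge(c_1\theta'^2)^{1/4}\,\frac{\theta_0}{10\,\theta'}=\frac{c_2}{\sqrt{\theta+\eta}},\qquad c_2=\frac{c_1^{1/4}\theta_0}{10}.
\]
Choose $\theta_*=c_2^2/2$ and $\eta\le\theta_*$. Then $Z\ge1$ on $\{\theta\le\theta_*\}$. Inserting \eqref{lyap} in \eqref{ground}, we find
\[
\frac{c_2}2\int_{\{\theta\le\theta_*\}}\frac{g^2}{\sqrt{\theta+\eta}}\,d\sigma\le\frac{\theta_0}{s}\,\E_N(g)+(C_0+1)2^{-s}\int g^2d\sigma .
\]
The proposition follows by letting $\eta\to0$.
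\end{proof}

We need two classical inequalities on the sphere $\SN$. Let $n=3N-4$ and $p=2n/(n-2)$. The sharp Sobolev inequality \cite{Bec} holds with the constant $12N/(n(n-2))$, and the first eigenvalue of the Laplacian is $n/(3N)$. Hence, for $N\ge10$ and every Lipschitz function $h$,
\begin{equation}\label{sphere}
\|h\|_{L^p}^2\le\|h\|_{L^2}^2+\frac2N\int|\nabla_Sh|^2d\sigma,\qquad\Var(h)\le2\int|\nabla_Sh|^2d\sigma .
\end{equation}
We shall often use the inequality $1+Cx\le(1+x)^C$, valid for $C\ge1$ and $x\ge0$.

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Let $N\ge400$ and $\int g^2d\sigma=1$. Write $\E=\E_N(g)$ and $\varepsilon_N=2^{-N/100}$. By Proposition \ref{hardy},
\begin{equation}\label{Delta}
\Delta:=\int_{\{\theta\le\theta_*\}}\frac{g^2}{\sqrt\theta}\,d\sigma\le C\Big(\frac\E N+\varepsilon_N\Big).
\end{equation}
Set
\[
\kappa=\min(1,\theta/\theta_*)^{q/2},\qquad h=\kappa g.
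\]
The map $\omega$ is $1$-Lipschitz. So each $\sqrt{\theta_P}$, and hence $\sqrt\theta$, is $N^{-1/2}$-Lipschitz on $\SN$. It follows that $\kappa$ is Lipschitz, with $|\nabla_S\kappa|\le C\,\one_{\{\theta\le\theta_*\}}$ almost everywhere. Together with \eqref{ellN} this gives
\begin{equation}\label{gradh}
\int|\nabla_Sh|^2d\sigma\le C(\E+\Delta).
\end{equation}

\smallskip
{\bf Step 1. The inequality with a small defect.}
Jensen's inequality for the probability measure $g^2\sigma$ gives
\[
\int g^2\log\big(\kappa^p|g|^{p-2}\big)\,d\sigma\le\log\int|h|^p\,d\sigma .
\]
Since $p/(p-2)=n/2$, this can be written as
\[
\Ent(g^2)\le\frac n2\Big(\log\|h\|_{L^p}^2+\int g^2\log\kappa^{-2}\,d\sigma\Big).
\]
By \eqref{sphere}, \eqref{gradh} and \eqref{Delta}, we have $\|h\|_{L^p}^2\le1+C(\E/N+\varepsilon_N)$. For the second term we note that
\[
\log\kappa^{-2}\le2q\log\big(1+\theta^{-1/2}\one_{\{\theta\le\theta_*\}}\big).
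\]
By Jensen's inequality again, its integral against $g^2\sigma$ is at most $2q\log(1+\Delta)$. We conclude that
\begin{equation}\label{defect}
\Ent(g^2)\le CN\log\Big(1+\frac\E N+\varepsilon_N\Big).
\end{equation}
The sequence $N\varepsilon_N$ is bounded. So, by homogeneity, every smooth $u$ satisfies
\begin{equation}\label{defect2}
\Ent(u^2)\le C\,\E_N(u)+C\int u^2d\sigma .
\end{equation}

\smallskip
{\bf Step 2. The Poincar\'e inequality.}
Assume in this step that $\int g\,d\sigma=0$. Since $\kappa=1$ outside $\{\theta\le\theta_*\}$,
\[
\int h^2d\sigma\ge1-\Delta,\qquad\Big(\int h\,d\sigma\Big)^2=\Big(\int(1-\kappa)g\,d\sigma\Big)^2\le\Delta .
\]
Hence $1-2\Delta\le\Var(h)\le C(\E+\Delta)$, and \eqref{Delta} gives $1\le C\E+C\varepsilon_N$. Choose $N_0\ge400$ so that $C\varepsilon_N\le1/2$ for $N\ge N_0$. For such $N$ and every smooth $u$ we obtain
\begin{equation}\label{poincare}
\Var(u)\le C\,\E_N(u).
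\end{equation}

\smallskip
{\bf Step 3. Removal of the defect.}
Let $\bar g=\int g\,d\sigma$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that
\[
\Ent(g^2)\le\Ent\big((g-\bar g)^2\big)+2\Var(g).
\]
With \eqref{defect2} and \eqref{poincare}, it gives $\Ent(g^2)\le C\E$. If $\E\le1$, then $\E\le2N\log(1+\E/N)$ and \eqref{LSI} follows. If $\E\ge1$, then $\varepsilon_N\le C\E/N$ and \eqref{LSI} follows from \eqref{defect}.
\end{proof}

In the next two proofs we use the law of $(v_1,v_2)$ under $\sigma$. Its density is proportional to
\begin{equation}\label{marginal}
\Big(1-\frac{|v_1|^2+|v_2|^2+|v_1+v_2|^2/(N-2)}{3N}\Big)_+^{(3N-11)/2}.
\end{equation}
This density converges pointwise to $M(v_1)M(v_2)$ as $N\to\infty$. For $N\ge8$ it is bounded by $Ce^{-(|v_1|^2+|v_2|^2)/4}$.

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
Fix a nonzero function $\zeta\in C_0^\infty(]0,1[)$. For large $R$, let $\varphi(v)$ be the multiple of $\zeta(R(|v|-R))$ that satisfies $\int\varphi^2M\,dv=1$, and take $g(V)=\varphi(v_1)$. By \eqref{marginal} and Jensen's inequality,
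\[
\lim_{N\to\infty}\Ent(g^2)=\int M\varphi^2\log\varphi^2\,dv\ge-\log\int_{|v|>R}M\,dv\ge\frac{R^2}4-C.
\]
On the shell $R<|v|<R+1/R$ the function $M$ varies by a bounded factor, so $\int M|\nabla\varphi|^2dv\le CR^2$. Since $\nabla\varphi$ is parallel to $v$,
\[
|z\times\nabla\varphi|\le\min(|z|,|v_*|)\,|\nabla\varphi|.
\]
For $v$ in the shell, we separate the regions $|z|\ge R/2$ and $|z|<R/2$ and get
\[
\int M(v_*)\,|z|^\gamma\min(|z|,|v_*|)^2\,dv_*\le CR^\gamma .
\]
Therefore
\[
\lim_{N\to\infty}\E_N(g)=\iint M(v)M(v_*)\,|z|^\gamma|z\times\nabla\varphi|^2\,dv\,dv_*\le CR^{2+\gamma}.
\]
The lower limit of the best constants is thus at least $R^{-\gamma}/C$, and $R$ is arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semigroup}]
By Fatou's lemma, \eqref{LSI} extends to the domain of the closed form. Estimate \eqref{decay} is the usual consequence of the logarithmic Sobolev inequality \cite[Theorem 5.2.1]{BGL}.

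For the kernel we follow the classical method of Gross, Davies--Simon and Bakry; see \cite[Chapter 7]{BGL}. By concavity of the logarithm, \eqref{LSI} implies, for $\int g^2d\sigma=1$ and every $y>0$,
\begin{equation}\label{tangent}
\Ent(g^2)\le\frac K{1+y}\,\E_N(g)+KN\Big(\log(1+y)-\frac y{1+y}\Big).
\end{equation}
Given $\beta>0$, let $r(t)$ solve $r'=\frac2Kr(1+\beta r)$ with $r(0)=2$. This function tends to infinity at the time $T$ determined by
\[
1+2\beta=\big(1-e^{-2T/K}\big)^{-1}.
\]
Let $u(t)=e^{tL_N}u_0$, where $u_0$ is bounded above and below by positive constants. With $g=(u/\|u\|_{L^r})^{r/2}$,
\[
\frac d{dt}\log\|u\|_{L^r}=\frac1{r^2}\Big(r'\Ent(g^2)-4(r-1)\E_N(g)\Big).
\]
We apply \eqref{tangent} with $y=\beta r$. The terms containing $\E_N(g)$ have a nonpositive sum, because $2r\le4(r-1)$. Integrating over $]0,T[$ gives
\[
\log\frac{\|u(T)\|_{L^\infty}}{\|u_0\|_{L^2}}\le KN\int_2^\infty\Big(\log(1+\beta r)-\frac{\beta r}{1+\beta r}\Big)\frac{dr}{r^2}=\frac{KN}2\log(1+2\beta).
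\]
By positivity and density, this extends to all $u_0\in L^2$. Taking $T=t/2$, we obtain
\[
\|e^{tL_N/2}\|_{L^2\to L^\infty}^2\le\big(1-e^{-t/K}\big)^{-KN}.
\]
In particular the semigroup has bounded kernels, and $-L_N$ has discrete spectrum $0=\lambda_0<\lambda_1\le\cdots$.

Let $\Pi$ be the orthogonal projection onto the constants. By symmetry and the semigroup property,
\begin{align*}
\|p_t-1\|_{L^\infty}&=\|e^{tL_N/2}-\Pi\|^2_{L^2\to L^\infty}\\
&=\operatorname*{ess\,sup}_V\int\big(p_{t/2}(V,V')-1\big)^2d\sigma(V')=\|e^{tL_N/2}\|_{L^2\to L^\infty}^2-1 .
\end{align*}
This proves the upper bound in \eqref{kernel}.

Replacing the supremum by the average over $V$ shows that
\[
\|p_t-1\|_{L^\infty}\ge\sum_{k\ge1}e^{-\lambda_kt}.
\]
Consider the functions $g=\sum_ib_i\,v_i\cdot e_1$, where $b\in\R^N$ and $\sum_ib_i=0$. They form a space of dimension $N-1$ orthogonal to the constants. By \eqref{marginal} they satisfy
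\[
\int g^2d\sigma=\frac{N}{N-1}|b|^2,\qquad\E_N(g)=\frac23|b|^2\int|v_{12}|^{2+\gamma}d\sigma\le C|b|^2.
\]
The min-max principle gives $\lambda_{N-1}\le C$, and the lower bound in \eqref{kernel} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meanfield}]
We may assume that $D=D(f)$ is finite. Let $\mu=f\,dv$ and $\theta=\theta(\mu)$, and let $P$ be a minimizer in the definition of $\theta$. Let $\chi$ be a smooth radial function with compact support and $0\le\chi\le1$. The matrix $\chi\tilde a$ is Lipschitz, and its divergence is $-2\chi\alpha z$. Integration by parts in $v$ and $v_*$ gives
\begin{multline*}
\iint\chi(z)\big[\tilde a(z):\nabla^2\psi_P(v)-4\alpha(z)z\cdot\nabla\psi_P(v)\big]ff_*\,dv\,dv_*\\
=-\iint\chi(z)\,\tilde a(z)\nabla\psi_P(v)\cdot(\xi-\xi_*)\,ff_*\,dv\,dv_* .
\end{multline*}
By the Cauchy--Schwarz inequality and \eqref{drift2}, the right side is at most $\sqrt{24\,\theta D}$. We let $\chi$ increase to $1$ and use \eqref{drift1}. This yields $2\le(C_0+\sqrt{24D})\sqrt\theta$, and hence
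\[
\theta^{-1}\le C(1+D).
\]

Now apply Lemma \ref{crucial} to the law of $(v,\xi(v))$ under $\mu$. We have $\int f\xi\,dv=0$ and $\int f\,\xi\cdot v\,dv=-3$. So $\xi+v$ is orthogonal in $L^2(\mu)$ to all the fields $b+\lambda v$, and the infimum in the lemma equals $I(f|M)$. We obtain
\[
I(f|M)\le C\,D(1+D)^q.
\]
Under \eqref{normal}, Stam's inequality \cite{Stam} reads
\[
H(f|M)\le\frac32\log\Big(1+\frac13I(f|M)\Big).
\]
Since $1+CD(1+D)^q\le(1+D)^{C+q}$ for $C\ge1$, the second inequality in \eqref{stam} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
For a nonnegative Schwartz function $f$,
\[
|\nabla f(v)|^2\le Cf(v)\sup_{|w-v|\le1}\big(f(w)+|\nabla^2f(w)|\big),
\]
so $\nabla\sqrt f$ decays rapidly. Theorem \ref{meanfield} therefore applies to a regular solution at each $t>0$. The same bound justifies the $H$-theorem: multiply \eqref{Landau} by $\log(f+\varepsilon)$, integrate, and let $\varepsilon\to0$ by dominated convergence. Thus $\mathcal H(t)=H(f(t)|M)$ is locally absolutely continuous, and
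\[
\mathcal H'=-D(f)\le1-e^{\mathcal H/K}.
\]
The function $y=1-e^{-\mathcal H/K}$ takes values in $[0,1[$ and satisfies $y'\le-y/K$. Hence $y(t)\le e^{-(t-s)/K}$ for $0<s<t$. Letting $s\to0$ gives \eqref{univH}.

Now let $0<\gamma\le1$. We use the following statement, which combines the smoothing and uniqueness results of \cite[Theorems 5--7]{DV1} with \cite[Theorem 1.1]{CLX}. Given $\tau>0$ and $\bar H>0$, there are $c,C'>0$, depending only on $\gamma$, $\tau$ and $\bar H$, such that for every regular solution and every $s>0$,
\[
H(f(s)|M)\le\bar H\quad\Longrightarrow\quad\big\|e^{c(-\triangle_v)^{1/2}}f(s+\tau)\big\|_{L^2}\le C'.
\]
For $t\ge t_0$ we take $\tau=t_0/2$ and $s=t-\tau\ge t_0/2$. By \eqref{univH}, $\bar H$ can be chosen to depend only on $\gamma$ and $t_0$.

From here on, constants may also depend on $t_0$. The Fourier transform $\hat u(k)$ of $u=f(t)-M$ satisfies $\|e^{c|k|}\hat u\|_{L^2}\le C$. The Csisz\'ar--Kullback inequality and \eqref{univH} give
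\[
\|\hat u\|_{L^\infty}\le C\|u\|_{L^1}\le Ce^{-t/(2K)}.
\]
Consequently
\[
\int e^{c|k|/2}|\hat u|^2dk\le\|\hat u\|_{L^\infty}\,\|e^{c|k|}\hat u\|_{L^2}\,\|e^{-c|k|/2}\|_{L^2}\le Ce^{-t/(2K)}.
\]
This is \eqref{univA}, with $c_0=c/4$.
\end{proof}

\section{Proof of Lemma \ref{crucial}}\label{section3}

The idea is to find three points that form a nondegenerate triangle, and to recover $\xi$ everywhere from its interactions with these three points. For $y=(v,\xi)$ and $y_*=(v_*,\xi_*)$ we write
\[
e(y,y_*)=\alpha(z)\,|z\times(\xi-\xi_*)|^2,\qquad\mathcal D=\iint e\,d\pi\,d\pi_* .
\]
We may assume that $\mathcal D$ is finite. Put
\[
\delta=\sqrt{\theta(\mu)/2}\le\frac12,\qquad R=\frac3\delta,\qquad\varrho=\frac{\delta^2}{8R}=\frac{\delta^3}{24}.
\]

We begin by checking that $\mu$ has some mass away from every line.

\begin{lem}\label{offline}
For every line $\ell\subset\R^3$,
\[
\mu\big\{v:\ |v|\le R,\ \dist(v,\ell)>\delta\big\}\ge\frac{\delta^2}2 .
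\]
\end{lem}

\begin{proof}
The vectors $(1,w)$ with $w\in\ell$ span a plane of $\R^4$. Let $P\in\mathcal G$ have this plane as its kernel. For $w\in\ell$ we have $|P(1,v)|=|P(0,v-w)|\le|v-w|$. Hence $\psi_P(v)\le\min\big(1,\dist(v,\ell)^2\big)$, and
\[
2\delta^2\le\theta_P(\mu)\le\delta^2+\mu\{\dist(v,\ell)>\delta\}.
\]
It remains to note that $\mu\{|v|>R\}\le3/R^2=\delta^2/3$.
\end{proof}

We call a triple $(x_1,x_2,x_3)$ of points of $\R^3$ \emph{admissible} if all $|x_k|\le R$, if $|x_1-x_2|>\delta$, and if $x_3$ is at distance greater than $\delta$ from the line through $x_1$ and $x_2$.

\begin{lem}\label{triangle}
If $(x_1,x_2,x_3)$ is admissible, then every line is at distance greater than $\varrho$ from at least one of the $x_k$.
\end{lem}

\begin{proof}
Let $d=x_2-x_1$ and $d'=x_3-x_1$. Then $|d\times d'|>\delta^2$ and $|d|,|d'|\le2R$. Suppose that all three points lie within distance $\varrho$ of a line. Decompose $d$ and $d'$ into components parallel and orthogonal to that line. Then $|d_\perp|,|d'_\perp|\le2\varrho$, and
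\[
|d\times d'|=|d_\perp\times d'+d_\parallel\times d'_\perp|\le8R\varrho=\delta^2,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{crucial}]
We proceed in three steps.

\smallskip
{\bf Step 1. Choice of the triangle.}
Draw $y_k=(x_k,\xi_k)$, $k=1,2,3$, independently with law $\pi$. The event $|x_1|\le R$ has probability at least $1/2$. Given $x_1$, apply Lemma \ref{offline} to any line through $x_1$. Given $x_1$ and $x_2$, apply it to the line through both. This shows that $(x_1,x_2,x_3)$ is admissible with probability at least $\delta^4/8$.

The nonnegative random variable
\[
S=\sum_{k=1}^3\int e(y,y_k)\,d\pi(y)+\sum_{1\le k<l\le3}e(y_k,y_l)
\]
has expectation $6\mathcal D$. We can therefore fix $y_1,y_2,y_3$ such that $(x_1,x_2,x_3)$ is admissible and
\begin{equation}\label{S}
S\le48\,\delta^{-4}\,\mathcal D .
\end{equation}

The function $e$ does not change when $\xi$ is replaced by $\xi-b-\lambda v$ in both of its arguments. We make this replacement, choosing $b$ and $\lambda$ so that
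\[
\xi_1=0,\qquad\xi_2\cdot(x_2-x_1)=0.
\]
It then suffices to bound $\int|\xi|^2d\pi$.

\smallskip
{\bf Step 2. A pointwise estimate.}
Let $y=(v,\xi)$ with $\xi\ne0$. Apply Lemma \ref{triangle} to the line through $v$ with direction $\xi$. It gives an index $k$ such that
\[
|(v-x_k)\times\xi|>\varrho\,|\xi| .
\]
In particular $|v-x_k|>\varrho$, so that $\alpha(v-x_k)\ge\varrho^\gamma$. Writing $\xi=(\xi-\xi_k)+\xi_k$, we obtain
\begin{equation}\label{point}
|\xi|^2\le2\varrho^{-2-\gamma}\,e(y,y_k)+2\varrho^{-2}\,|v-x_k|^2\,|\xi_k|^2 .
\end{equation}

\smallskip
{\bf Step 3. Conclusion.}
Since $\xi_1=0$, $\xi_2\perp x_2-x_1$ and $|x_2-x_1|>\varrho$, we have
\[
|\xi_2|^2\le\varrho^{-2-\gamma}e(y_1,y_2)\le\varrho^{-2-\gamma}S .
\]
If $\xi_3\ne0$, we apply \eqref{point} to $y=y_3$. The index $k$ is then $1$ or $2$, because $|x_3-x_k|>\varrho$. In all cases we get
\[
\sum_{k=1}^3|\xi_k|^2\le CR^2\varrho^{-4-\gamma}S .
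\]

Finally we bound the right side of \eqref{point} by its sum over $k$ and integrate against $\pi$. Since $\int|v-x_k|^2d\mu\le R^2+3$,
\[
\int|\xi|^2d\pi\le2\varrho^{-2-\gamma}S+2\varrho^{-2}(R^2+3)\sum_{k=1}^3|\xi_k|^2\le CR^4\varrho^{-6-\gamma}S .
\]
By \eqref{S} and the definitions of $R$ and $\varrho$, the last expression is at most $C\delta^{-26-3\gamma}\mathcal D$. As $\delta^2=\theta(\mu)/2$ and $2q=26+3\gamma$, the lemma is proved.
\end{proof}

\end{document}
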